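\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\ff}{\mathfrak{f}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\def\SL{{\rm SL}}
\def\GL{{\rm GL}}
\def\SO{{\rm SO}}
\def\SU{{\rm SU}}
\def\Sp{{\rm Sp}}
\def\U{{\rm U}}

\begin{document}

\title{Unitary Periods for $\SO(2n+1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

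\begin{abstract}
The Bernstein centres of two even orthogonal groups are used to calculate the multiplicity of every character of $\U(n)$ in every discrete series representation of a $p$-adic $\SO(2n+1)$. This answers, for these representations, a question of Prasad and Takloo-Bighash. The multiplicity counts the endoscopic decompositions of the Langlands parameter which satisfy a condition on local epsilon factors.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we solve, for discrete series representations of $p$-adic groups of any rank, a branching problem raised by Prasad and Takloo-Bighash \cite{PT} in the second remark after their Conjecture 2. The problem is to decide which characters of $\U(n)$ are quotients of a given representation of $\SO(2n+1)$. They expected the answer to involve the root number of the tensor product of a symplectic representation with a two dimensional orthogonal one. Other questions in \cite{PT} have since been studied at length: local Bessel models in \cite{W2,MW}, B\"ocherer's conjecture in \cite{FM}, and linear periods in \cite{Xue}. For this one we know of no earlier answer in general rank. Root numbers turn out to be half of the answer. The other half is endoscopy.

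Let $k$ be a finite extension of $\Q_p$, where $p=2$ is allowed, and let $K=k(\sqrt\Delta)$ be a quadratic field extension with quadratic character $\omega$. Let $V$ be a hermitian space of dimension $n\ge1$ over $K$. We also regard $V$ as a quadratic space of dimension $2n$ over $k$. For $c\in k^*$ put $W=V\oplus\langle c\rangle$, so that
$$H=\U(V)\ \subset\ G=\SO(W).$$
The two choices of $V$ give the split and the non-split form of $\SO(2n+1)$. Let $\chi$ be a character of the group $K^1$ of elements of norm one, viewed as a character of $H$ through the determinant. It defines a two dimensional orthogonal representation of the Weil group $\cW_k$,
$$\rho=\Ind_K^k\big(x\mapsto\chi(x/\bar x)\big).$$
Its determinant is $\omega$. It is either irreducible or a sum of two distinct characters of order at most $2$.

Put $\cW'_k=\cW_k\times\SL_2(\C)$. A \emph{discrete parameter} is a direct sum $\phi$ of distinct irreducible symplectic representations of $\cW'_k$. The discrete series representations of the two forms of $\SO(2n+1)$ are the representations $\pi(\phi,\eta)$, where $\phi$ is a discrete parameter of dimension $2n$ and $\eta$ assigns a sign to each irreducible $\alpha\subset\phi$. The group is split exactly when the product of these signs is $1$, and $\eta=1$ gives the generic representation. For a symplectic $\alpha$ define
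$$\epsilon_\chi(\alpha)=\epsilon(\alpha\otimes\rho)\,\omega(-1)^{\dim\alpha/2}\in\{\pm1\},$$
all epsilon factors being taken at $s=1/2$.

\begin{thm}\label{main}
Let $\pi=\pi(\phi,\eta)$ be a discrete series representation of $\SO(W)$. Then $\dim\Hom_{\U(V)}(\pi,\chi)$ is the number of ordered decompositions $\phi=\phi_e\oplus\phi_o$ such that
\begin{enumerate}
\item $\dim\phi_e=2\lceil n/2\rceil$ and $\dim\phi_o=2\lfloor n/2\rfloor$;
\item $\eta(\alpha)=\epsilon_\chi(\alpha)$ for every irreducible $\alpha\subset\phi_e$;
\item $\eta(\alpha)=1$ for every irreducible $\alpha\subset\phi_o$.
\end{enumerate}
\end{thm}

For $n=1$ this is the theorem of Tunnell and Saito \cite{Tu,Sai}, which we will use. In higher rank it has the following consequences.

\begin{cor}\label{cor}
Let $\chi$ be any character of $K^1$.
\begin{enumerate}
\item The sum over all $\eta$ of the multiplicities of $\chi$ in $\pi(\phi,\eta)$ is the number of subrepresentations of $\phi$ of dimension $2\lfloor n/2\rfloor$. It depends neither on $\chi$ nor on $K$.
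\item If $n\geq2$ and $\phi$ is irreducible, then $\chi$ is a quotient of no member of the packet of $\phi$.
\item The split group $\SO(2n+1)$ has generic discrete series representations in which $\chi$ has multiplicity $\binom{n}{\lfloor n/2\rfloor}$.
\end{enumerate}
\end{cor}

Thus multiplicity one fails for every $n\ge2$, although it holds for the compact real groups \cite{Kr}. Also, the dimension count in \cite{PT}, which suggests that most representations carry a $\U(n)$-invariant form, is not a guide to the discrete series.

The proof passes through a global theorem.

\begin{thm}\label{global}
Let $E/F$ be a CM extension of a totally real field, $V$ a totally positive definite hermitian space of dimension $n$ over $E$, and $W=V\oplus\langle c\rangle$ with $c$ totally positive. Let $\chi$ be an automorphic character of $\U(1)$ which is trivial at infinity. Let $\Pi$ be an automorphic representation of $\SO(W)$ whose infinitesimal character at every real place is $(h_1,\dots,h_n)$, where
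\begin{equation}\label{lac}
h_n\ge5/2,\qquad h_i>4n\,h_{i+1}\quad(1\le i<n).
\end{equation}
If the period integral over $\U(V)$ against $\chi^{-1}$ is nonzero on $\Pi$, then the transfer of $\Pi$ to $\GL_{2n}$ is an isobaric sum of two representations of symplectic type, of degrees $2\lceil n/2\rceil$ and $2\lfloor n/2\rfloor$.
\end{thm}

\begin{rem}
The dual group of the spherical variety $\GL_n\backslash\SO(2n+1)$ is $\Sp(2\lceil n/2\rceil)\times\Sp(2\lfloor n/2\rfloor)$, see \cite{KS}. So condition (1) of Theorem \ref{main} is what the conjectures of Sakellaridis and Venkatesh \cite{SV} suggest. This variety is their standard example of one which is not wavefront, so their finiteness theorem does not apply to it. Its unramified spectrum is covered by \cite{Sak}. For $n=2$ our problem is close to the spectral decomposition of $\Sp(2)\backslash\Sp(4)$, which Gan and Gomez \cite{GG} obtained by theta correspondence.
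\end{rem}

\begin{rem}
We do not treat archimedean fields, or representations outside the discrete series. We use the endoscopic classification for orthogonal groups. For the results left pending in \cite{Ar}, see \cite{AGIKMS,HD}.
\end{rem}

We close the introduction with an outline of the proof. The space $H\backslash G$ is induced from the symmetric space $\U(n)\backslash\SO(2n)$, and it is also equal to the symmetric space $\U(n+1)\backslash\SO(2n+2)$. Three Bernstein centres therefore act on its functions. A global argument gives a linear relation among them, and this splits $\Hom_H(\pi,\chi)$ into pieces indexed by the decompositions $\phi=\phi_e\oplus\phi_o$. Each piece can be expressed in two ways through Gross--Prasad multiplicities of $\pi$ against representations of an even orthogonal group. These representations are usually not tempered, and we never identify them. Instead we show that one expression is unchanged when $\phi_o$ is suitably modified, and the other when $\phi_e$ is. Alternating the two modifications, which may raise $n$ as well as lower it, we arrive at $n=1$.

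\section{Parameters and the Gross--Prasad multiplicities}

This section collects the facts about Langlands parameters which we take from the literature.

\subsection{Local parameters}
Let $S_a$ be the irreducible representation of $\SL_2(\C)$ of dimension $a$, also viewed as a representation of $\cW'_k$. For a representation $\phi$ of $\cW'_k$, define a representation of $\cW_k$ by
$$\lambda(\phi)(w)=\phi\big(w,{\rm diag}(|w|^{1/2},|w|^{-1/2})\big).$$
A tempered $\phi$ is determined by $\lambda(\phi)$, as one sees by removing the largest exponents one after another. An irreducible representation $\sigma$ of a special orthogonal group over $k$ has a Langlands parameter $\phi_\sigma$, which we view as a self-dual representation of $\cW'_k$. Put $\lambda_\sigma=\lambda(\phi_\sigma)$. Only finitely many $\sigma$ have a given $\lambda_\sigma$. We use two standard properties of the correspondence; see \cite{Ar,MR,Is,CZ1,AMS}.

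\begin{itemize}
\item[(L1)] The map $\sigma\mapsto\lambda_\sigma$ is compatible with passing to subquotients of parabolically induced representations. Hence for $w\in\cW_k$ there is an element $z(w)$ of the Bernstein centre which acts on each $\sigma$ by $\tr\lambda_\sigma(w)$.
\item[(L2)] For a supercuspidal representation $\tau$ of $\GL_j(k)$, the Plancherel measure $\mu(s,\tau\otimes\sigma)$ has the same zeros and poles as
$$\gamma(s,\tau\otimes\lambda_\sigma)\,\gamma(-s,\tau^\vee\otimes\lambda_\sigma)\,\gamma(2s,\tau,R)\,\gamma(-2s,\tau^\vee,R).$$
Here $R$ is $\Lambda^2$ for even and ${\rm Sym}^2$ for odd orthogonal groups.
\end{itemize}

\subsection{Root numbers}
For $\alpha$ symplectic and $\xi$ orthogonal put
$$[\alpha,\xi]=\epsilon(\alpha\otimes\xi)\,(\det\xi)(-1)^{\dim\alpha/2}\in\{\pm1\}.$$
This is multiplicative in both variables, and $\epsilon_\chi(\alpha)=[\alpha,\rho]$.

For a self-dual representation $M$ of $\cW_k$ one has $\epsilon(M)^2=(\det M)(-1)$ and $\epsilon(M\boxtimes S_a)=\epsilon(M)^a(-1)^{(a-1)\dim M^{\cW_k}}$; compare \cite[\S4.2]{PT}. Let $\alpha=\tau\boxtimes S_a$ be irreducible symplectic and $\xi=\tau'\boxtimes S_b$ irreducible orthogonal. If $\tau\cong\tau'$ then $ab$ is even. The Clebsch--Gordan formula therefore gives
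\begin{equation}\label{eps}
\epsilon(\alpha\otimes\xi)=\epsilon(\tau\otimes\tau')^{ab}\cdot
\begin{cases}(-1)^{\min(a,b)}&\text{if }\tau\cong\tau',\\ 1&\text{otherwise.}\end{cases}
\end{equation}
Since $S_b\otimes S_2=S_{b+1}\oplus S_{b-1}$, it follows that for irreducible symplectic $\alpha,\alpha'$,
\begin{equation}\label{detect}
[\alpha,\alpha'\otimes S_2]=-1\quad\text{if and only if}\quad\alpha\cong\alpha'.
\end{equation}

\subsection{Branching for orthogonal groups}
Let $V'$ be a quadratic space of even dimension, let $c\in k^*$, and let $W'$ be a space with
\begin{equation}\label{adj}
W'=V'\oplus\langle c\rangle\qquad\text{or}\qquad V'=W'\oplus\langle-c\rangle.
\end{equation}
For representations $\sigma$ of $\SO(V')$ and $\pi$ of $\SO(W')$, let $m(\sigma,\pi)$ be the dimension of the space of linear forms on $\sigma\otimes\pi$ invariant under the smaller group. Irreducible representations of $\SO(W')$ are self-dual, which we use without comment. A standard module of $\SO(V')$ is a representation
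\begin{equation}\label{std}
I=\delta_1|\cdot|^{s_1}\times\dots\times\delta_t|\cdot|^{s_t}\rtimes\sigma_0,\qquad s_1\ge\dots\ge s_t>0,
\end{equation}
with the $\delta_i$ unitary discrete series and $\sigma_0$ tempered. We call $I$, and its Langlands quotient, \emph{small} if $s_i\le1/2$ for all $i$.

The next theorem combines Waldspurger's theorem \cite{W2} with \cite[Proposition 1.3]{MW}. The signs are those of \cite{GGP}.

\begin{thm}[M{\oe}glin, Waldspurger]\label{GP}
Suppose that the parameter $\Phi_0$ of $\sigma_0$ in \eqref{std} is a sum of irreducible orthogonal representations. Let $\pi=\pi(\phi,\eta)$ be a discrete series representation of $\SO(W')$. Then $m(I,\pi)\le1$, with equality if and only if
\begin{enumerate}
\item $\eta(\alpha)=[\alpha,\Phi_0]$ for every irreducible $\alpha\subset\phi$;
\item $\eta_{\sigma_0}(\xi)=[\phi,\xi]$ for every $\xi\subset\Phi_0$ of even dimension.
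\end{enumerate}
Here $\eta_{\sigma_0}$ is the character of the component group attached to $\sigma_0$. Its normalisation depends on $c$, and is the same in the two cases of \eqref{adj}.
\end{thm}

\subsection{Global parameters}
Let $F$ be a totally real field.

\begin{itemize}
\item[(G1)] An automorphic representation $\Sigma$ of a totally definite special orthogonal group over $F$ has an Arthur parameter $\psi(\Sigma)=\boxplus_i\,\Pi_i\boxtimes S_{d_i}$. It matches the Satake parameters of $\Sigma$ at almost all places and its infinitesimal characters at the real places. The $\Pi_i$ are self-dual and cuspidal. For odd groups each $\Pi_i\boxtimes S_{d_i}$ is of symplectic type. For even groups each is of orthogonal type, and the determinant of $\psi(\Sigma)$ is the discriminant character. See \cite{Ar,Is,CZ2,Shin}.
\item[(G2)] A self-dual cuspidal representation of $\GL_{2m}(\A_F)$ whose infinitesimal characters have distinct entries in $\frac12+\Z$ is tempered at every finite place. It has $\ell$-adic Galois representations, whose Frobenius eigenvalues and Hodge--Tate weights are its Satake parameters and infinitesimal characters, twisted by $|\cdot|^{1/2}$. See \cite{Ca} and \cite[Theorem 2.1.1]{BLGGT}.
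\end{itemize}

\section{Integrals of matrix coefficients}

We need to know that invariant forms are obtained by integrating matrix coefficients. Statements of this kind are proved for various pairs in \cite{SV,Zh,BP}. We include a proof of the version we use. It is an application of the support projections of Meyer and Solleveld \cite{MS}.

\begin{lem}\label{building}
Let $H\subset G$ be connected reductive groups over $k$ with compact centres, and $\chi$ a smooth unitary character of $H$. Let $\pi$ be a smooth representation of $G$ whose matrix coefficients are integrable on $H$. Suppose that $v\in\pi$ satisfies
$$\int_H\langle\pi(h)v,\tilde v\rangle\chi(h)^{-1}dh=0\qquad\text{for all }\tilde v\in\pi^\vee.$$
Then $\ell(v)=0$ for all $\ell\in\Hom_H(\pi,\chi)$.
\end{lem}

\begin{proof}
By \cite{La}, the building $\cB_H$ embeds $H$-equivariantly in $\cB_G$, each apartment mapping affinely into an apartment. The image is closed and convex. Fix $x_0\in\cB_H$. Let $J_x$, for $x\in\cB_G$, be the congruence subgroups of \cite{SS}, of a level so deep that $J_0=J_{x_0}$ fixes $v$. They have the following properties \cite{SS,Vi}. The group $J_x=J_\ff$ depends only on the facet $\ff$ containing $x$, and $J_{g\ff}=gJ_\ff g^{-1}$. Further $J_y\subset J_\ff$ for $y\in\bar\ff$, and $J_y\subset J_xJ_0$ for $y$ on the segment $[x_0,x]$.

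Let $p_\ff$ be the operator of averaging over $J_\ff$. Let $e(\ff)$ be the Euler characteristic with compact supports of $\ff\cap\cB_H$. Let $Y$ be a finite subcomplex of $\cB_G$ which is star-shaped about $x_0$. We claim that
\begin{equation}\label{euler}
\sum_{\ff\subset Y}e(\ff)\,p_\ff v=v.
\end{equation}
The vector $p_\ff v$ is the average of $\pi(g)v$ over the set $J_\ff J_0$, so it depends only on this set. For a set $T$ of this form, let $a(T)$ be the sum of the $e(\ff)$ over the $\ff\subset Y$ with $J_\ff J_0=T$. By the properties above, $\{x\in Y\cap\cB_H: J_x\subset T\}$ is a compact polyhedron, star-shaped about $x_0$. So its Euler characteristic $\sum_{T'\subset T}a(T')$ is $1$. By induction on $T$ we get $a(J_0)=1$ and $a(T)=0$ for $T\ne J_0$. This proves \eqref{euler}.

The facets meeting $\cB_H$ form finitely many $H$-orbits, and $e$ is constant on each. The stabiliser $H_\ff$ is compact and open in $H$. The sum of $\ell(p_{\ff'}v)$ over the orbit of $\ff$ is
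$$\vol(H_\ff)^{-1}\int_H\chi(h)\,\langle\pi(h^{-1})v,\ell\circ p_\ff\rangle\,dh,$$
which converges absolutely and vanishes. Apply $\ell$ to \eqref{euler} and let $Y$ exhaust $\cB_G$. This gives $\ell(v)=0$.
\end{proof}

Let $\Xi$ be Harish-Chandra's function and $\varsigma(g)=1+\log\|g\|$, both bi-invariant under a special maximal compact subgroup $K_0$. We refer to \cite{W1} for their properties. Coefficients of discrete series representations are $O(\Xi\varsigma^{-m})$ for every $m$. Consider an orthogonal group in $d$ variables, and an element $a$ of a maximal split torus with eigenvalues $t_i^{\pm1}$, where $|t_1|\le|t_2|\le\dots\le1$. Up to constants and powers of $\varsigma(a)$,
\begin{equation}\label{Xi}
\Xi(a)\ \text{ has the size of }\ \prod_i|t_i|^{d/2-i}.
\end{equation}

\begin{lem}\label{L2}
Let $H=\U(V)$ and $G=\SO(W)$ be as in the introduction.
\begin{enumerate}
\item Let $\pi$ be a discrete series representation of $G$. The forms $\ell\in\Hom_H(\pi,\chi)$ for which all the functions $g\mapsto\ell(\pi(g)v)$ are square integrable on $H\backslash G$ separate the points of the space of coinvariants $\pi_{H,\chi}$.
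\item There is an $m$ such that the coefficients of smooth vectors in $L^2(H\backslash G,\chi^{-1})$ are $O(\Xi\varsigma^m)$.
\end{enumerate}
\end{lem}

\begin{proof}
An element $a$ of the split torus of $H$, with eigenvalues $t_i^{\pm1}$ over $K$, has each of these eigenvalues twice over $k$. By \eqref{Xi}, $\Xi_G(a)$ has the size of $\prod|t_i|^{2n+2-4i}$. This is the modulus character of the minimal parabolic subgroup of $H$. By the Cartan decomposition, $\Xi_G\varsigma^{-m}$ is therefore integrable on $H$ for large $m$.

So Lemma \ref{building} applies to $\pi$. For a coefficient $f$ of $\pi$,
$$\int_{H\backslash G}\Big(\int_H|f(hg)|dh\Big)^2dg=\int_H\int_G|f(hg)f(g)|\,dg\,dh.$$
This is finite, since the inner integral on the right is again $O(\Xi\varsigma^{-m})$ for all $m$. Part (1) follows.

For (2), put $\theta(x)=\int_H\Xi(hx)\varsigma(hx)^{-m}dh$. The identity $\int_{K_0}\Xi(x\kappa g)d\kappa=\Xi(x)\Xi(g)$ gives
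$$\int_{K_0}\theta(x\kappa g^{\pm1})d\kappa\le\Xi(g)\varsigma(g)^m\theta(x).$$
By Schur's test, averaging over $K_0gK_0$ has norm at most $\Xi(g)\varsigma(g)^m$ on $L^2(H\backslash G)$. The absolute value of a smooth vector is dominated by a $K_0$-invariant square integrable function, and (2) follows.
\end{proof}

\begin{lem}\label{add}
In the situation of \eqref{adj}, let $\pi$ be a discrete series representation of $\SO(W')$ and $I$ a small standard module of $\SO(V')$. Then $m(I,\pi)$ is the sum of the $m(\sigma,\pi)$ over the Jordan--H\"older factors $\sigma$ of $I$.
\end{lem}

\begin{proof}
Let $a$ lie in the split torus of the smaller group $G'$. As $I$ is small, its coefficients at $a$ are $O(\Xi_{\SO(V')}(a)\prod|t_i|^{-1/2})$. By \eqref{Xi}, the function $\Xi$ of the larger group has the size of $\Xi_{G'}(a)\prod|t_i|^{1/2}$. So in both cases of \eqref{adj} the coefficients of $I\otimes\pi$ on $G'$ are $O(\Xi_{G'}^2\varsigma^{-m})$ for all $m$, and hence integrable.

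Let $I_1\subset I_2$ be subrepresentations of $I$. Since $I_2^\vee\to I_1^\vee$ is onto, Lemma \ref{building}, applied to $G'\subset\SO(V')\times\SO(W')$, shows that $(I_1\otimes\pi)_{G'}\to(I_2\otimes\pi)_{G'}$ is injective. Taking coinvariants is right exact, so the lemma follows.
\end{proof}

\section{The two even orthogonal groups}\label{two}

Starting from $V_n=V$ and $c_n=c$, put $c_N=\Delta^{N-n}c$ and choose hermitian spaces $V_N$ of dimension $N\ge1$ with
$$V_{N+1}=V_N\oplus Ke_N,\qquad (e_N,e_N)=c_N.$$
This is possible for $N<n$ because a hermitian space of dimension at least $2$ represents every element of $k^*$. Put
$$W_N=V_N\oplus ke_N,\qquad G_N=\SO(V_N),\qquad \cS_N=\ind_{\U(V_N)}^{G_N}\chi^{-1},$$
where $\ind$ is compact induction. As quadratic spaces,
$$W_N=V_N\oplus\langle c_N\rangle,\qquad V_N=W_{N-1}\oplus\langle-c_N\rangle.$$
So $W_N$ and $W_{N-1}$ are the two spaces of \eqref{adj} for $(V_N,c_N)$. All the $W_N$ lie in one Witt class.

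Let $\cS=\ind_H^G\chi^{-1}$, and let $L^2$ be its Hilbert completion. The group $G$ is the stabiliser in $G_{n+1}$ of $\sqrt\Delta\,e_n$. By Witt's theorem, $\U(V_{n+1})$ is transitive on the vectors of the same length as this one, with stabiliser $H$. Thus $G_{n+1}=\U(V_{n+1})G$ and $\U(V_{n+1})\cap G=H$. This gives two descriptions of $\cS$, both compatible with the inner products:
\begin{equation}\label{twoways}
\cS=\cS_{n+1}|_G,\qquad \cS=\ind_{G_n}^G\cS_n.
\end{equation}
For $N\in\{n,n+1\}$, the element $z_N(w)$ of the Bernstein centre of $G_N$ given by (L1) therefore acts on $\cS$, commuting with $G$. It is not yet clear that $z_n(w)$ and $z_{n+1}(w')$ commute with each other. Put
$$\rho_N=\begin{cases}0&N\text{ even},\\ \rho&N\text{ odd},\end{cases}\qquad\qquad T_N(w)=\frac{z_N(w)-\tr\rho_N(w)}{|w|^{1/2}+|w|^{-1/2}}.$$
We keep the notation $z(w)$ for the element of the Bernstein centre of $G$. In the next three sections we prove that $T_n(w)+T_{n+1}(w)=z(w)$ on $\cS$.

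\section{Finite dimensional and unramified representations}

\subsection{Finite dimensional representations}
Put $r=\lfloor N/2\rfloor$. We use the Cartan--Helgason theorem and its extension to characters \cite{Sch}. An irreducible algebraic representation of $\SO(2N)$ contains the character $\det^m$ of $\GL_N$ at most once. If it contains it, its highest weight has the form
\begin{equation}\label{weights}
\begin{aligned}
&(a_1,a_1,\dots,a_r,\pm a_r)&&\text{for $N$ even},\\
&(a_1,a_1,\dots,a_r,a_r,\pm m)&&\text{for $N$ odd}.
\end{aligned}
\end{equation}
The sign is fixed by the embedding of $\GL_N$. For $m=0$ all dominant weights of this form occur.

Consider now the compact real groups, with $\chi=1$. Let $\Lambda$ be the representation of $\SO(2n+1)$ with highest weight $(b_1,\dots,b_n)$ and infinitesimal character $h_i=b_i+n-i+\frac12$. By the interlacing rule, exactly one weight \eqref{weights} is linked to $\Lambda$ by restriction for each $N\in\{n,n+1\}$. It is $(b_1,b_1,b_3,b_3,\dots)$ for $N=n+1$ and $(b_2,b_2,b_4,b_4,\dots)$ for $N=n$. Call the corresponding representation $\Lambda_N$. In particular $\Lambda$ occurs in the functions on $\U(n)\backslash\SO(2n+1)$. The infinitesimal character of $\Lambda_N$, viewed in $\GL_{2N}$, consists of the numbers
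\begin{equation}\label{inf}
\pm h_i\pm\tfrac12\qquad(i\equiv N-n\bmod 2),
\end{equation}
together with $0,0$ when $N$ is odd.

\subsection{Unramified representations}
In this subsection all data are unramified, $K$ may be $k\oplus k$, and $q$ is the order of the residue field. Satake parameters are viewed as multisets of eigenvalues, that is, as elements of the group ring $\Z[\C^*]$. Put $Q=[q^{1/2}]+[q^{-1/2}]$.

\begin{lem}\label{unr1}
Let $K=k\oplus k$, and let $\sigma$ be an irreducible unramified quotient of $\cS_N$. Then the Satake parameter of $\sigma$ is that of $\rho_N$ plus a multiple of $Q$.
\end{lem}

\begin{proof}
We use \cite[Theorem 1.2.1]{Sak}. Let $X$ be a homogeneous spherical variety with reductive stabiliser for a split group. The theorem says that the Satake parameter of an unramified quotient of $C_c^\infty(X(k))$ is conjugate into $\delta^{-1/2}A_X^*$. Here $\delta$ is the modulus character of a Borel subgroup, and $A_X^*$ is the subtorus of the dual torus spanned by the weights of $X$.

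Take $X=\GL_N\backslash(\SO(2N)\times\GL_1)$, with $\GL_N$ mapping to $\GL_1$ by the determinant. Its weights are given by \eqref{weights}, and $\delta^{1/2}$ has exponents $(N-1,\dots,1,0)$. So the first $2r$ coordinates of the Satake parameter come in pairs with ratio $q$, up to inverting the last one. For odd $N$ the remaining coordinate is the value of $\chi^{\pm1}$ at a uniformiser. Since $\rho=\chi\oplus\chi^{-1}$ here, the lemma follows.
\end{proof}

\begin{lem}\label{unr2}
Let $N\in\{n,n+1\}$. Let $\sigma$ be an unramified representation of $G_N$ whose Satake parameter is that of $\rho_N$ plus $Q\cdot t$, where $t=\sum_{i=1}^r([\mu_i]+[\mu_i^{-1}])$. If $\pi$ is an unramified representation of $G$ with $m(\sigma,\pi)\ne0$, then the Satake parameter of $\pi$ contains the multiset $t$.
\end{lem}

\begin{proof}
View the $\mu_i$ as unramified characters. Then $\sigma$ is a subquotient of $\zeta\rtimes\sigma_0$, where
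$$\zeta=(\mu_1\circ{\det}_{\GL_2})\times\dots\times(\mu_r\circ{\det}_{\GL_2})$$
and $\sigma_0$ is a character of $\SO(0)$ or $\SO(2)$.

Suppose first that $N=n+1$. Then $\pi$ is a subquotient of the restriction of $\zeta\rtimes\sigma_0$ to $G$. This restriction is described by Mackey theory in \cite[\S15]{GGP} and \cite[\S1.4]{MW}. It has a finite filtration with quotients
$$|\det|^{1/2}\zeta^{(j)}\rtimes R_j\qquad(j\ge0),$$
where $\zeta^{(j)}$ is the normalised derivative of \cite{BZ} and $R_j$ is a smooth representation of a smaller orthogonal group. (The factor $|\det|^{1/2}$ comes from the modulus characters when $j=0$, and from the functor $\Psi^+$ of \cite{BZ} when $j>0$.) Apply the Leibniz rule. The $i$-th factor of $\zeta$ contributes to the cuspidal support of a constituent of $|\det|^{1/2}\zeta^{(j)}$ either $\{\mu_i,\mu_i|\cdot|\}$ or $\{\mu_i\}$. So the cuspidal support of $\pi$ contains $\mu_1,\dots,\mu_r$, counted with multiplicity.

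If $N=n$, then $\pi$ is a quotient of $\ind_{G_n}^G\sigma$. Form the representation $1\rtimes\sigma$ of $\SO(W\oplus\langle-c\rangle)$, induced from the stabiliser of an isotropic line. The open $G$-orbit on isotropic lines is $G_n\backslash G$, so $\ind_{G_n}^G\sigma\subset(1\rtimes\sigma)|_G$. The previous argument now applies with $1\times\zeta$ in place of $\zeta$.
\end{proof}

\section{The global theorem for definite groups}

We take $F,E,V,c,\chi$ as in Theorem \ref{global}, and use the notation $H,G,G_n,G_{n+1},\rho_N$ for the global objects. Fix $\Lambda$ whose infinitesimal character satisfies \eqref{lac}. Let $\cS(\A)$ be the subspace of $\ind_{H(\A)}^{G(\A)}\chi^{-1}$ on which $G$ acts through $\Lambda$ at every real place. For $f\in\cS(\A)$ form the Poincar\'e series
$$\Theta f(g)=\sum_{\gamma\in H(F)\backslash G(F)}f(\gamma g).$$
Write $(\Theta f)_\Pi$ for its $\Pi$-isotypic component. We call $\Pi$ \emph{distinguished} if this is nonzero for some $f$. By unfolding, a representation as in Theorem \ref{global} with nonzero period has distinguished complex conjugate, and the two have the same Arthur parameter.

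The map $\Theta$ factors in two ways, corresponding to \eqref{twoways}. First, $H(F)\backslash G(F)=\U(V_{n+1})(F)\backslash G_{n+1}(F)$, so $\Theta f$ is the restriction to $G(\A)$ of a Poincar\'e series on $G_{n+1}$. Second, summing over $H(F)\backslash G_n(F)$ maps $f$ into the representation induced from automorphic forms on $G_n$, and $\Theta f$ is obtained by then summing over $G_n(F)\backslash G(F)$. In either case decompose the automorphic forms on $G_N$ into isotypic components. For each $N\in\{n,n+1\}$ this gives a finite sum
\begin{equation}\label{sum}
(\Theta f)_\Pi=\sum_{\Sigma}(\Theta f)_{\Sigma,\Pi}
\end{equation}
over automorphic representations $\Sigma$ of $G_N$. Say that $\Sigma$ is \emph{attached} to $\Pi$ if its term is nonzero for some $f$. In that case $\Sigma$ has component $\Lambda_N$ at the real places. At each finite place $u$, the component $\Sigma_u$ is a quotient of the local space $\cS_N$, and $m(\Sigma_u,\Pi_u)\neq0$. A distinguished $\Pi$ has an attached representation on each of $G_n$ and $G_{n+1}$. So Theorem \ref{global} follows from the next proposition.

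\begin{prop}\label{param}
Let $\Sigma_n$ and $\Sigma_{n+1}$ be attached to $\Pi$. There are isobaric representations $\Pi_n$ and $\Pi_{n+1}$ of symplectic type, tempered at all finite places, with $\Pi_N$ of degree $2\lfloor N/2\rfloor$, such that
$$\psi(\Sigma_N)=(\Pi_N\boxtimes S_2)\boxplus\rho_N,\qquad\psi(\Pi)=\Pi_n\boxplus\Pi_{n+1}.$$
They depend only on $\Pi$.
\end{prop}

\begin{proof}
\emph{Step 1.} The infinitesimal character \eqref{inf} does not contain three consecutive integers. So by (G1), $\psi(\Sigma_N)=(\Pi_N\boxtimes S_2)\boxplus\Pi'$, where $\Pi_N$ and $\Pi'$ are sums of self-dual cuspidal representations, those in $\Pi_N$ being of symplectic type.

By Lemma \ref{unr1}, at almost every place $u$ split in $E$ the difference of the Satake parameters of $\Pi'$ and $\rho_N$ is a multiple of $Q$. A nonzero multiple of $Q$ involves two numbers whose absolute values have ratio at least $q$. By \cite{JS}, all the numbers in our difference have absolute value strictly between $q^{-1/2}$ and $q^{1/2}$. Hence $\Pi'_u=\rho_{N,u}$.

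For even $N$ this gives $\Pi'=0$. For odd $N$ it shows that $\Pi'$ has degree $2$. It is self-dual with determinant $\omega_{E/F}$, so at almost every inert place its Satake parameter is $\{1,-1\}$, as is that of $\rho$. Thus $\Pi'=\rho_N$ in both cases. It follows that the infinitesimal character of $\Pi_N$ consists of the $\pm h_i$ with $i\equiv N-n\bmod2$.

\medskip
\emph{Step 2.} No two of the numbers $\pm h_i$ differ by $1$, so $\psi(\Pi)$ is a sum of cuspidal representations. Thus (G2) applies to the constituents of $\psi(\Pi)$, $\Pi_n$ and $\Pi_{n+1}$. It gives temperedness, and semisimple Galois representations $r$, $r_n$ and $r_{n+1}$. Put $r'=r_n\oplus r_{n+1}$, and let $\Gamma$ be the Zariski closure of the image of $r\oplus r'$. We extend scalars to $\C_\ell$. By Lemma \ref{unr2} and the Chebotarev density theorem,
\begin{equation}\label{div}
\det(X-r_N(\gamma))\ \text{ divides }\ \det(X-r(\gamma))\qquad(\gamma\in\Gamma).
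\end{equation}
We will show that $\tr r(\gamma)=\tr r'(\gamma)$. We may assume that $\gamma$ is semisimple. It then normalises a maximal torus $T$ of the identity component of $\Gamma$ \cite[Theorem 7.5]{St}.

A conjugate of a Hodge--Tate cocharacter takes values in $T$ \cite{Sen}. Up to a common shift, its weights in each of $r$ and $r'$ are the $2n$ distinct numbers $\pm h_i$. By \eqref{div}, every weight of $T$ in $r'$ is a weight in $r$. So $r$ and $r'$ have the same weights, each with multiplicity one.

\medskip
\emph{Step 3.} The element $\gamma$ permutes these weights, and only the fixed ones contribute to its traces. Let $\nu$ be a fixed weight, and let $\gamma$ act on the corresponding line of $r'$ by $c'$. For $t\in T$ we have
$$\det(X-r(\gamma t))=\prod_C\Big(X^{|C|}-c_C\prod_{\nu'\in C}\nu'(t)\Big),$$
where $C$ runs over the cycles of the permutation and the $c_C$ are constants. By \eqref{div}, $c'\nu(t)$ is a root for every $t$. Since $T$ is irreducible, it is a root of one and the same factor for every $t$. For that cycle, $\nu$ is the average of the weights in $C$.

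Now no $\pm h_j$ is the average of two or more distinct members of $\{\pm h_i\}$. Indeed, cancel opposite pairs in the sum. If nothing remains, the average is $0$. Otherwise let $h_i$ be the largest absolute value remaining. By \eqref{lac}, the absolute value of the average lies between $h_i/3n$ and $2h_i/3$, and no $h_j$ lies there. Hence $C=\{\nu\}$ and $c_C=c'$. This proves that the traces agree, and therefore $\psi(\Pi)=\Pi_n\boxplus\Pi_{n+1}$.

Finally, this equality holds for every pair of attached representations. Fixing one and varying the other shows that $\Pi_n$ and $\Pi_{n+1}$ depend only on $\Pi$.
\end{proof}

To use this at a ramified place we need a weak form of local-global compatibility. We recall the usual argument by Plancherel measures; compare \cite{GI}.

\begin{lem}\label{lg}
Let $\Sigma$ be as in {\rm(G1)}, and suppose that $v$ is the only place of $F$ above $p$. Then $\lambda_{\Sigma_v}=\bigoplus_i\lambda(\phi_{\Pi_{i,v}}\otimes S_{d_i})$.
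\end{lem}

\begin{proof}
Let $\tau$ be a unitary supercuspidal representation of $\GL_j(F_v)$. After an unramified twist, it is the component at $v$ of a cuspidal automorphic representation $\mathcal T$. At each place $u$, let $R_u(s)$ be the quotient of $\mu(s,\mathcal T_u\otimes\Sigma_u)$ by the product of gamma factors in (L2), formed with $\psi(\Sigma)_u$. Compare the functional equation of the Eisenstein series of $\mathcal T\otimes\Sigma$ with those of the Rankin--Selberg, exterior square and symmetric square $L$-functions. This shows that $\prod_{u\in S}R_u(s)$ has no zeros or poles, for a large finite set of places $S$.

At real places the zeros and poles of $R_u$ lie in a horizontal strip. At finite places $R_u$ is a rational function of $q_u^{-s}$. As $\log p/\log p'$ is irrational for primes $p'\ne p$, a vertical progression of zeros or poles of $R_v$ cannot be cancelled by the other places. So $R_v$ has none.

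For real $x$, let $a(x)$ be the multiplicity of $\tau|\cdot|^x$ in the difference of the two sides of the lemma. The order of $R_v$ at $x$ is $2a(x)-a(x-1)-a(x+1)$. This vanishes for all $x$, and $a$ has finite support. Hence $a=0$.
\end{proof}

\section{From global to local}

We return to the local field $k$. Poincar\'e series carry the information of the last section to $L^2$, in the manner of Burger, Li and Sarnak \cite{BLS}; see also \cite{PS,SV}.

Let $\mathcal R$ be the set of functions on $\cW_k$ of the form
$$w\mapsto\big(\tr\lambda(\phi_n)(w),\ \tr\lambda(\phi_{n+1})(w)\big).$$
Here $\phi_N$ is a representation of $\cW'_k$ of dimension $2\lfloor N/2\rfloor$, algebraic on $\SL_2(\C)$ and unitary on $\cW_k\times\SU(2)$, but not necessarily continuous on $\cW_k$. By Tychonoff's theorem, $\mathcal R$ is compact for pointwise convergence.

\begin{prop}\label{identity}
The operators $T_n(w)$ and $T_{n+1}(w)$, for $w\in\cW_k$, extend to a commuting family of bounded self-adjoint operators on $L^2$. Their joint spectrum is contained in $\mathcal R$, and
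$$T_n(w)+T_{n+1}(w)=z(w).$$
\end{prop}

\begin{proof}
Choose a totally real field $F$ with $F\otimes\Q_p=k$, and let $v$ be the place above $p$. By weak approximation, choose $E,V,c$ as in Theorem \ref{global} which give our local data at $v$, with $c$ taken up to squares. The compact group $\U(1)(F_\infty)\times K^1$ embeds in $\U(1)(F)\backslash\U(1)(\A)$. So $\chi$ extends to an automorphic character trivial at infinity.

Let our operators act on $\cS(\A)$ at the place $v$. Let $\Pi$ be distinguished. By Proposition \ref{param} and Lemma \ref{lg}, applying $T_N(w)$ to $f$ multiplies every term of \eqref{sum} by the same real number $\tr\lambda(\phi_{\Pi_{N,v}})(w)$. Applying $z(w)$ multiplies $(\Theta f)_\Pi$ by the sum of these two numbers. Thus $\Pi$ defines a real valued point $x_\Pi\in\mathcal R$. Let $P$ be a noncommutative polynomial in the operators $T_N(w)$ and $z(w)$. Then
\begin{equation}\label{eigen}
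(\Theta Pf)_\Pi=P(x_\Pi)\,(\Theta f)_\Pi,
\end{equation}
where $z(w)$ is evaluated as $T_n(w)+T_{n+1}(w)$.

Let $0\neq f_v\in\cS$. Complete it to a nonzero pure tensor $f\in\cS(\A)$. At an auxiliary finite place $u$, take $f_u$ supported in a small neighbourhood of the base point of $H\backslash G$. We claim that if this neighbourhood is small enough, then for $f'=f$ and $f'=Pf$,
\begin{equation}\label{inner}
\langle\Theta f',\Theta f\rangle=\vol(H(F)\backslash H(\A))\,\langle f',f\rangle.
\end{equation}
The left side unfolds to
$$\int_{H(F)\backslash G(\A)}\ \sum_{\gamma\in H(F)\backslash G(F)}f'(\gamma g)\overline{f(g)}\,dg,$$
so we must show that only the trivial coset contributes. Let $J$ be multiplication on $V_{n+1}$ by a nonzero element of $E$ of trace zero. Put $J_g=g^{-1}Jg$, which depends only on $Hg$. If $f'(\gamma g)f(g)\ne0$, then the element
$$\tr(J_\gamma J)-\tr(J^2)=\tr(J_{\gamma g}J_g)-\tr(J^2)$$
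of $F$ lies in a fixed compact subset of $\A$, and is as small as we please at $u$. So it is zero, and then $\tr((J_\gamma-J)^2)=0$. But $J_\gamma-J$ is skew-adjoint for a definite form. Hence $J_\gamma=J$ and $\gamma\in H(F)$, which proves \eqref{inner}.

By \eqref{eigen} and \eqref{inner}, the number $\langle Pf_v,f_v\rangle/\langle f_v,f_v\rangle$ is a convex combination of the numbers $P(x_\Pi)$. Taking $P=T_N(w)$ shows that this operator is symmetric and bounded. If $P$ is a commutator, or $T_n(w)+T_{n+1}(w)-z(w)$, we get $P=0$. Finally let $x\notin\mathcal R$ be real valued. Since $\mathcal R$ is closed, some finite sum of squares $\sum(T_N(w)-x_N(w))^2$ is bounded below by a positive constant on the real valued points of $\mathcal R$. The corresponding operator has the same lower bound, so $x$ is not in the joint spectrum.
\end{proof}

Let $\pi=\pi(\phi,\eta)$ be a discrete series representation of $G$, and put
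$$C=(\cS\otimes\pi)_G=\pi_{H,\chi}.$$
The dual of $C$ is $\Hom_H(\pi,\chi)$, and the operators $T_N(w)$ act on $C$. Call a linear form on $C$ \emph{bounded} if it extends continuously from $\cS$ to $L^2$, for each vector of $\pi$. By Lemma \ref{L2}(1), bounded forms separate the points of $C$. They factor through the $\pi$-isotypic part of $L^2$.

On this isotypic part $z(w)=\tr\lambda(\phi)(w)$. By Proposition \ref{identity}, a point of the joint spectrum there satisfies $\lambda(\phi_n)\oplus\lambda(\phi_{n+1})=\lambda(\phi)$, and so $\phi_n\oplus\phi_{n+1}=\phi$. There are finitely many such points. A polynomial in the $T_N(w)$ which vanishes at all of them kills the isotypic part, and therefore kills $C$. Hence $C$ is the direct sum of the joint eigenspaces for these points.

From now on we write $\phi_e$ and $\phi_o$ for the summands $\phi_N$ with $N$ even and odd. Their dimensions are $2\lceil n/2\rceil$ and $2\lfloor n/2\rfloor$. A triple $D=(\phi_e,\phi_o,\eta)$ with these dimensions, such that $\pi(\phi_e\oplus\phi_o,\eta)$ is a discrete series representation of $\SO(W_n)$, will be called a \emph{datum of rank $n$}. Let $d(D)$ be the dimension of the corresponding eigenspace $C(D)$. For the moment it might be infinite. We have shown that
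\begin{equation}\label{decomp}
\dim\Hom_H(\pi(\phi,\eta),\chi)=\sum_{\phi=\phi_e\oplus\phi_o}d(\phi_e,\phi_o,\eta).
\end{equation}

For a datum $D$ and $N\in\{n,n+1\}$, put
$$\Phi=(\phi_N\otimes S_2)\oplus\rho_N.$$
This is a tempered representation of $\cW'_k$ of dimension $2N$, all of whose irreducible constituents are orthogonal. For an irreducible representation $\sigma$ of $G_N$, let $m_N(\sigma)\le\infty$ be its multiplicity as a direct summand in the Hilbert completion of $\cS_N$.

\begin{prop}\label{formula}
For each $N\in\{n,n+1\}$, with the convention $\infty\cdot0=0$,
$$d(D)=\sum_{\lambda_\sigma=\lambda(\Phi)}m_N(\sigma)\,m(\sigma,\pi).$$
\end{prop}

\begin{proof}
Let $G'$ be the smaller of $G$ and $G_N$. By \eqref{twoways}, $C=(\cS_N\otimes\pi)_{G'}$. Since $\phi_N$ determines the decomposition of $\phi$, the space $C(D)$ is the eigenspace on which $z_N(w)=\tr\lambda(\Phi)(w)$ for all $w$. Only finitely many $\sigma$ have $\lambda_\sigma=\lambda(\Phi)$. So the same eigenspace in the completion of $\cS_N$ is a Hilbert sum of irreducible representations $\sigma_j$, each such $\sigma$ occurring $m_N(\sigma)$ times.

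The projection of $\cS_N$ to the smooth vectors of a finite sum of the $\sigma_j$ has dense image, and is onto by admissibility. Hence $C(D)$ maps onto any finite sum of the spaces $(\sigma_j\otimes\pi)_{G'}$. This gives the inequality $\ge$.

Conversely, the points of $C(D)$ are separated by the bounded forms which vanish on the other eigenspaces. As the $z_N(w)$ are self-adjoint, such a form factors through the orthogonal projection of $L^2$ onto the Hilbert sum of the $\sigma_j$ if $N=n+1$, and of their unitary inductions to $G$ if $N=n$. It is determined by its components, and the $j$-th component is given by a $G'$-invariant form on $\sigma_j\otimes\pi$. This gives the inequality $\le$.
\end{proof}

\section{Changing one half of the parameter}

The numbers $m_N(\sigma)$ in Proposition \ref{formula} do not involve the complement of $\phi_N$ in $\phi$. In this section we show that the numbers $m(\sigma,\pi)$ depend on this complement only through a few signs. We keep the notation $D,N,\Phi$, and assume $N\ge2$.

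\begin{lem}\label{small}
If $m_N(\sigma)\ne0$ and $\lambda_\sigma=\lambda(\Phi)$, then $\sigma$ is small.
\end{lem}

\begin{proof}
Let $\sigma$ be the Langlands quotient of \eqref{std}, with $t\geq 1$ and $\delta_1$ a representation of $\GL_j(k)$. Let $X,X^*\subset V_N$ be the corresponding dual isotropic subspaces of dimension $j$. For $x\in k^*$, let $a(x)\in G_N$ act by $x$ on $X$, by $x^{-1}$ on $X^*$, and trivially on their orthogonal complement. The Jacquet module of $\sigma$ has the exponent $-s_1$ on $\GL_j$. By Casselman's asymptotic formula, $\sigma$ has a coefficient whose absolute value at $a(x)$ is
$$|x|^{j(2N-j-1)/2-js_1}$$
for all small $x$.

Suppose that $j<N$. Choose an anisotropic vector $e$ orthogonal to $X\oplus X^*$. Then $a(x)\in\SO(e^\perp)$. As in Section \ref{two}, the restriction of $\cS_N$ to $\SO(e^\perp)$ is induced from a unitary group in $N-1$ variables. By Lemma \ref{L2}(2) and \eqref{Xi}, our coefficient is bounded by $|x|^{j(2N-j-2)/2}$ times a power of $\log|x|^{-1}$. Therefore $s_1\le1/2$.

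Suppose that $j=N$. Then $V_N$ is split. Its discriminant is $\Delta^N$, so $N$ is even and $\Phi=\phi_N\otimes S_2$ with $\dim\phi_N=N$. Let $\tau\boxtimes S_a$ be the parameter of $\delta_1$, so that $N=a\dim\tau$. Since $\lambda_\sigma=\lambda(\Phi)$, every constituent of $\phi_N$ has the form $\tau\boxtimes S_b$, and $b\le a$ for reasons of dimension. Comparing the largest exponents gives $s_1+(a-1)/2\le a/2$.
\end{proof}

\begin{prop}\label{move}
Write $\phi=\phi_N\oplus\phi'\oplus\beta$. Let $\tilde\phi=\phi_N\oplus\phi'\oplus\tilde\beta$ be a discrete parameter of dimension $2N-2$ or $2N$. Assume that
\begin{itemize}
\item[(a)] $\alpha\otimes S_2\not\subset\Phi$ for every irreducible $\alpha\subset\beta\oplus\tilde\beta$;
\item[(b)] $[\beta,\xi]=[\tilde\beta,\xi]$ for every $\xi\subset\Phi$ of even dimension.
\end{itemize}
If $\eta(\alpha)\ne[\alpha,\rho_N]$ for some irreducible $\alpha\subset\beta$, then $d(D)=0$.

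Otherwise, let $\tilde\eta$ be equal to $\eta$ on $\phi_N\oplus\phi'$ and to $[\,\cdot\,,\rho_N]$ on $\tilde\beta$. Then the summands $\phi_N$ and $\phi'\oplus\tilde\beta$, together with $\tilde\eta$, form a datum $\tilde D$ of rank $N-1$ or $N$, and $d(D)=d(\tilde D)$.
\end{prop}

\begin{proof}
Let $I$ be a small standard module \eqref{std} of $G_N$ whose constituents have $\lambda_\sigma=\lambda(\Phi)$. Every constituent of $\lambda(\Phi)$ is the twist of a self-dual representation by some $|\cdot|^x$ with $x\in\frac12\Z$. So the $\delta_i$ are self-dual, and all the $s_i$ are equal to $1/2$. Let $\theta$ be the sum of the parameters of the $\delta_i$. Since a tempered parameter is determined by $\lambda$,
$$\Phi=\Phi_0\oplus(\theta\otimes S_2).$$
In particular the constituents of $\theta$ are symplectic, and Theorem \ref{GP} applies to $I$. An irreducible $\alpha\subset\beta\oplus\tilde\beta$ does not occur in $\phi_N$, and by (a) it does not occur in $\theta$. So \eqref{detect} gives
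\begin{equation}\label{same}
[\alpha,\Phi_0]=[\alpha,\Phi]=[\alpha,\rho_N].
\end{equation}

In the first case of the proposition, \eqref{same} and Theorem \ref{GP} give $m(I,\pi)=0$. The same then holds for the Langlands quotient of $I$. By Lemma \ref{small} and Proposition \ref{formula}, $d(D)=0$.

In the second case, (b) with $\xi=\Phi$ shows that the product of the signs $\tilde\eta$ equals the product of the signs $\eta$. So $\tilde\pi=\pi(\tilde\phi,\tilde\eta)$ is a representation of $\SO(W_{N-1})$ or $\SO(W_N)$, and $\tilde D$ is a datum. By \eqref{same}, condition (1) of Theorem \ref{GP} holds for $\pi$ if and only if it holds for $\tilde\pi$. By (b), the same is true of condition (2). Hence
$$m(I,\pi)=m(I,\tilde\pi)$$
for every $I$ as above.

The Langlands quotient of $I$ occurs in $I$ once. All other constituents have strictly smaller Langlands exponents in the dominance order \cite[XI.2.13]{BW}, and in particular they are small. By Lemma \ref{add} and induction on the exponent, $m(\sigma,\pi)=m(\sigma,\tilde\pi)$ for every small irreducible $\sigma$ with $\lambda_\sigma=\lambda(\Phi)$. Now apply Lemma \ref{small}, and Proposition \ref{formula} for $D$ and $\tilde D$ with the same $N$.
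\end{proof}

\section{Proof of Theorem \ref{main}}

By \eqref{decomp}, the theorem follows from this assertion about data $D=(\phi_e,\phi_o,\eta)$:
\begin{equation}\label{goal}
d(D)=\begin{cases}1&\text{if $\eta=\epsilon_\chi$ on $\phi_e$ and $\eta=1$ on $\phi_o$},\\0&\text{otherwise.}\end{cases}
\end{equation}
In rank $1$ there is only one decomposition, and \eqref{goal} is the theorem of Tunnell and Saito. So let $n\ge2$.

The complement of $\phi_N$ is $\phi_o$ for even $N$ and $\phi_e$ for odd $N$. In both cases the sign which \eqref{goal} prescribes on it is $[\,\cdot\,,\rho_N]$. So whenever Proposition \ref{move} applies, it either proves \eqref{goal} for $D$ or reduces it to \eqref{goal} for $\tilde D$.

\subsection{Elementary parameters}
Call a symplectic representation \emph{elementary} if it is irreducible, two dimensional, and trivial on $\SL_2(\C)$. There are infinitely many elementary $\alpha$ with either value of $\epsilon_\chi(\alpha)$. To see this, let $L=k(\sqrt b)$ be a field. Let $\nu$ be a sufficiently ramified character of $L^*$ which restricts to $\omega_{L/k}$ on $k^*$, and put $\alpha=\Ind_L^k\nu$. By \cite[4.16]{De}, $\epsilon(\alpha\otimes\rho)=\omega({\rm Nm}_{L/k}\,y)$, where $y\in L^*$ represents $\nu$ near $1$. We may take $y$ of trace zero, so that $\epsilon_\chi(\alpha)=\omega(b)$. As $k^*/k^{*2}$ has order at least $4$, both signs occur.

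An elementary representation is \emph{new} if it does not occur in $\phi|_{\cW_k}$. New elementary representations satisfy (a). There are only finitely many possibilities for the function $\xi\mapsto[\alpha,\xi]$ on subrepresentations of $\Phi$. So there are infinitely many disjoint pairs of new elementary representations with the same function. Adding such a pair to $\tilde\beta$ preserves (a) and (b), and raises the dimension by $4$.

Consequently, in Proposition \ref{move} it is enough to find $\tilde\beta$ satisfying (a) and (b) with $\dim\tilde\beta\le\dim\beta$. Adding pairs then brings $\dim\tilde\phi$ to $2N-2$ or $2N$.

We now argue by induction on the number of constituents of $\phi$ which are not elementary. In the next two subsections we select such a constituent $\beta$. We then take for $N$ the member of $\{n,n+1\}$ with $\beta\not\subset\phi_N$.

\subsection{Orthogonal constituents not contained in $\rho$}
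Suppose that $\phi$ has a constituent $\beta=\tau\boxtimes S_a$ with $\tau$ orthogonal and $\tau\not\subset\rho$. Then $a$ is even. Choose $a$ minimal for this $\tau$. Every $\tau\boxtimes S_{a'}\subset\phi_N$ has $a'\ge a+2$, so every $\tau\boxtimes S_b\subset\Phi$ has $b>a$. Thus $\tau\boxtimes S_{a-1}\not\subset\Phi$, and $\beta$ satisfies (a).

Let $\xi=\tau'\boxtimes S_b\subset\Phi$ be irreducible. If $\tau'\cong\tau$, then $\min(a,b)=a$ is even. So \eqref{eps} gives $\epsilon(\beta\otimes\xi)=\det(\tau\otimes\tau')(-1)^{ab/2}$ in all cases, and hence
$$[\beta,\xi]=(\det\tau)(-1)^{(a/2)\dim\xi}.$$
Therefore $[\beta,\xi]=1$ for every $\xi\subset\Phi$ of even dimension. We may take $\tilde\beta=0$, and the induction applies.

\subsection{The remaining constituents}
Suppose now that every constituent $\tau\boxtimes S_a$ of $\phi$ has $\tau$ symplectic or $\tau\subset\rho$. Then the irreducible constituents $\xi=\tau'\boxtimes S_b$ of $\Phi$ are of two kinds:
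\begin{enumerate}
\item $\tau'$ is symplectic and $b$ is even;
\item $\tau'\subset\rho$ and $b$ is odd.
\end{enumerate}
Say that an irreducible symplectic $\alpha=\tau\boxtimes S_a$ lies \emph{above} $\Phi$ if every $\tau\boxtimes S_b\subset\Phi$ has $b<a$. Such an $\alpha$ satisfies (a). By \eqref{eps}, it has $[\alpha,\xi]=1$ for $\xi$ of the first kind, and $[\alpha,\xi]=[\alpha,\tau']$ for $\xi$ of the second kind.

Let $\xi\subset\Phi$ have even dimension. The sum of the $\tau'$ over its constituents of the second kind then has even dimension. So, with multiplicities read modulo $2$, this sum is $e(\xi)\rho$ for some $e(\xi)\in\{0,1\}$. We obtain
\begin{equation}\label{above}
[\alpha,\xi]=\epsilon_\chi(\alpha)^{e(\xi)}\qquad\text{for every $\alpha$ above $\Phi$.}
\end{equation}

If $\phi$ has a constituent $\beta=\tau\boxtimes S_a$ which is not elementary, choose it with $a$ maximal for this $\tau$. Then $\beta$ lies above $\Phi$. Let $\tilde\beta$ be a new elementary representation with $\epsilon_\chi(\tilde\beta)=\epsilon_\chi(\beta)$. It also lies above $\Phi$, and \eqref{above} gives (b). The induction applies again.

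\subsection{Lowering the rank}
It remains to treat the case where all constituents of $\phi$ are elementary. Here we use induction on $n$, and take $N=n$. The complement of $\phi_n$ has $\lceil n/2\rceil$ constituents, and all of them lie above $\Phi$.

If $n$ is even, $\Phi$ has no constituent of the second kind. Take for $\beta$ one constituent of the complement, and $\tilde\beta=0$. If $n$ is odd, then $n\ge3$. Take for $\beta$ the sum of two constituents of the complement, and for $\tilde\beta$ a new elementary representation with $\epsilon_\chi(\tilde\beta)=\epsilon_\chi(\beta)$.

In both cases (a) holds, (b) follows from \eqref{above}, and $\dim\tilde\phi=2n-2$. So Proposition \ref{move} reduces \eqref{goal} to a datum of rank $n-1$ with elementary constituents. This proves \eqref{goal}, and with it Theorem \ref{main}. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
Each decomposition of $\phi$ with the required dimensions satisfies conditions (2) and (3) of Theorem \ref{main} for exactly one $\eta$. This gives the first two assertions. For the third, take $\eta=1$, and let $\phi$ be a sum of $n$ distinct elementary representations $\alpha$ with $\epsilon_\chi(\alpha)=1$.
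\end{proof}

\end{document}
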